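\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bv}{\mathbf v}
\newcommand{\dd}{\mathrm d}
\newcommand{\hh}{\widehat h}
\newcommand{\hD}{\widehat\Delta}
\DeclareMathOperator{\Ric}{Ric}
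\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Torus actions that preserve an Einstein metric in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which effective $\T^2$-actions on closed simply connected four-manifolds preserve an Einstein metric. Li and Sun showed that the invariant spheres of such an action have self-intersection $0$ or $\pm1$, and they constructed the metric when there are at most three rod directions. We prove the following.
\begin{itemize}
\item An invariant Einstein metric exists for every \emph{stable} action, meaning that no chain of invariant spheres carries a certain conical ALE gravitational instanton. Stable actions can have any number of rod directions.
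\item If an invariant Einstein metric exists and a chain of invariant spheres has a neighborhood $N$ bounded by a lens space, then $|\pi_1(\partial N)|<\chi(N)$. In particular, the self-intersection bound is not sufficient.
\item The existence problem has a complete combinatorial answer when $b_2\le9$, when there are at most five rod directions, when some circle subgroup acts semi-freely, and up to equivariant connected sums with $\mathbb S^2\times\mathbb S^2$.
\end{itemize}
Whether stability is necessary in general remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T^2$ act effectively on a closed simply connected four-manifold $M$. This paper addresses the problem of deciding whether the action preserves an Einstein metric. Infinite families of such metrics were recently found by Li--Sun \cite{LS}, Ozuch \cite{Oz}, Broder--Lafuente \cite{BL} and Chu--Stern \cite{CS}.

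The orbit space is a disk with $m=\chi(M)$ corners \cite{OR}. Over its $i$-th edge, or \emph{rod}, lies an invariant sphere $\Sigma_i$, fixed by the circle generated by a primitive vector $v_i\in\Z^2/\pm1$. The cyclic list of these vectors is the \emph{rod structure}, and it determines the action. Consecutive vectors form a basis of $\Z^2$, and $e_i=[\Sigma_i]^2$ satisfies $|e_i|=|\det(v_{i-1},v_{i+1})|$. The most general known results are due to Li and Sun.
\begin{itemize}
\item If the action preserves an Einstein metric, then $|e_i|\le1$ for all $i$ \cite[Proposition 7.11]{LS}.
\item If every $v_i$ is one of $(1,0),(0,1),(1,1)$ in some lattice basis, then the action preserves an Einstein metric \cite[Theorem 9.2]{LS}.
\end{itemize}
From these they deduce that $M$ has a toric Einstein metric, for some action, exactly when $\chi\ge3|\tau|$ \cite[Theorem 1.2]{LS}. The necessity of this inequality was also proved in \cite{BL}. All the toric Einstein metrics constructed in the four papers above have at most three rod directions, and actions with $|e_i|\le1$ and more directions were left undecided.

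Our results are stated in terms of chains. A \emph{chain of length $n$}, where $2\le n\le m$, is a string of $n+1$ consecutive rod vectors, which we relabel $(v_0,\dots,v_n)$. Its \emph{determinant} is
\[
D=|\det(v_0,v_n)|.
\]
If $D\ne0$, then $\Sigma_1\cup\dots\cup\Sigma_{n-1}$ has an invariant neighborhood $N$ with $\chi(N)=n$, and $\partial N$ is a lens space with fundamental group of order $D$.

\begin{definition}\label{def:stable}
A chain is \emph{destabilizing} if the interior of $N$ carries a toric Ricci-flat ALE metric that is smooth, except for cone angles $2\pi\beta_0,2\pi\beta_n\ge2\pi$ along the two noncompact invariant surfaces. In the terminology of Definition \ref{def:ALE}, this is an ALE instanton with rod data $(v_0/\beta_0,v_1,\dots,v_{n-1},v_n/\beta_n)$. The action is \emph{stable} if it has no destabilizing chain.
\end{definition}

\begin{theorem}[Existence Theorem]\label{thm:existence}
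Every stable action preserves an Einstein metric. Moreover, the Li--Sun virtual count of such metrics is $1$ modulo $2$.
\end{theorem}

Stability can often be read off from the lattice. Call a chain \emph{enclosed} if $D\neq0$ and $v_1,\dots,v_{n-1}$ all lie in the interior of the parallelogram with vertices $\pm v_0,\pm v_n$.

\begin{theorem}[Arithmetic criterion]\label{thm:criterion}
Suppose that $|e_i|\le1$ for all $i$, and that $D\le\sqrt n$ for every enclosed chain. Then the action is stable, and so it preserves an Einstein metric.
\end{theorem}

With three directions there are no enclosed chains, so this extends the existence theorem of Li and Sun. Their theorem is the starting point of our proof. In the other direction, the bound $|e_i|\le1$ is the case $n=2$ of the following.

\begin{theorem}[Obstruction Theorem]\label{thm:obstruction}
If the action preserves an Einstein metric, then $D<n$ for every chain.
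\end{theorem}

The two criteria meet in several natural classes.

\begin{corollary}[Classification]\label{cor:class}
\leavevmode
\begin{enumerate}
\item Suppose $b_2(M)\le9$. The action preserves an Einstein metric if and only if $|e_i|\le1$ for all $i$ and no four consecutive self-intersections are $\pm(1,-1,1,-1)$.
\item Suppose the action has at most five rod directions, or that some circle subgroup acts semi-freely. It preserves an Einstein metric if and only if $|e_i|\le1$ for all $i$.
\item An arbitrary action preserves an Einstein metric after sufficiently many equivariant connected sums with the product action on $\mathbb S^2\times\mathbb S^2$ if and only if $|e_i|\le1$ for all $i$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:examples}
Set $f_0=(1,0)$, $f_1=(0,1)$ and $f_{k+1}=f_k+f_{k-1}$. For $k\ge3$, the rod structure
\[
(f_0,f_1,\dots,f_k,f_{k-1},\dots,f_1)
\]
defines an action on $(k-1)(\CP^2\#\overline{\CP^2})$ with $k+1$ directions and $|e_i|\le1$. It preserves an Einstein metric for $k=3,4$. It does not for $k\ge5$, because $\det(f_0,f_5)=5$. So the number five in part (2) is optimal.

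On the other hand, the circle generated by $(0,1)$ acts semi-freely for
\[
(1,0),(0,1),(1,1),(0,1),\dots,(1,k),(0,1),(1,k-1),\dots,(1,1),(0,1),
\]
and again $|e_i|\le1$. This action preserves an Einstein metric, has $k+2$ directions, and contains a chain with $D=k$ and $n=2k$. So the linear bound in Theorem \ref{thm:obstruction} has the right order.
\end{remark}

The proof of Theorem \ref{thm:existence} follows Li and Sun in counting solutions across a family of singular Einstein metrics. They vary a cone angle and glue. We let the rod vectors be arbitrary real vectors, so that their directions can vary too, and no further gluing is needed. This requires a compactness theorem that does not use a lattice. It comes from the fact that a natural conformal metric on the orbit space has curvature between $-9/2$ and $-4$. The Schwarz lemma then determines the quotient metric, up to a bounded factor, from the conformal positions of the corners. Compactness can fail only when corners collide, and then an ALE instanton appears. The interior rod vectors of such an instanton are shorter than the longer of its two outer ones. Truncating all rod vectors at a decreasing length therefore meets no degeneration if the action is stable. This leads to unit vectors, which can be rotated into three directions.

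Theorem \ref{thm:obstruction} comes from a divergence inequality, integrated over a region that is cut out around the chain by a level set.

\begin{remark}\label{rem:credit}
All our estimates rely on the sign of a Weyl eigenvalue, found in \cite{LS} and independently in \cite{BL}. The function $V$ below generalizes the Gibbons--Hawking potential, and the use of eigenfunctions on the hyperbolic plane recalls the toric self-dual metrics of Joyce \cite{Jo} and Calderbank--Pedersen \cite{CP}. Conical toric ALE instantons with prescribed rod lengths were constructed by Kunduri--Lucietti \cite{KL}.

For smooth toric ALE instantons, the role of lattice points in a parallelogram determined by the end was discovered by Andersson--Dahl--Nilsson \cite{ADN2}. They use their closed formula \cite{ADN1} to prove that such an instanton is hyperk\"ahler when the group at infinity lies in $SU(2)$, in particular when it has order $1,2,3,4$ or $6$. Proposition \ref{prop:ALE}(2) and Lemma \ref{lem:five} are counterparts of that idea. We need the former for real rod data and prove it by a maximum principle.
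\end{remark}

Section \ref{sec:data} introduces real rod data and the basic identities. Section \ref{sec:estimates} contains the a priori estimates and Section \ref{sec:ends} the compactness theorem. Section \ref{sec:ALE} studies the ALE limits. Theorem \ref{thm:existence} is proved in Section \ref{sec:existence}, Theorem \ref{thm:obstruction} in Section \ref{sec:obstruction}, and the remaining statements in Section \ref{sec:class}. Section \ref{sec:discussion} describes what is left open.

\section{Real rod data and toric Einstein metrics}\label{sec:data}

\subsection{Real rod data}
Let $\ft=\R^2$. Let $B$ be an oriented disk with rods $I_1,\dots,I_m$ and vertices $p_k$, where $p_k$ lies between $I_{k-1}$ and $I_k$. \emph{Rod data} are a cyclic list $\bv=(v_1,\dots,v_m)$ in $\ft/\pm1$ with
\[
\delta_k:=|\det(v_{k-1},v_k)|>0.
\]
Let $B_k$ be the union of $B^\circ$, the point $p_k$ and the two open rods next to it. In
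\[
B_k\times\ft/2\pi(\Z v_{k-1}+\Z v_k),
\]
collapse the circles generated by $v_{k-1}$ and $v_k$ over their rods. The result is a smooth four-manifold $M_k$. A $\ft$-invariant tensor on $B^\circ\times\ft$ is \emph{regular} if it extends smoothly to every $M_k$. A \emph{toric Einstein metric with rod data $\bv$} is a regular metric with
\[
\Ric(g)=3l\,g,\qquad l\ge0.
\]
When $B$ is compact we normalize $l=1$. If $\beta_kv_k$ are the primitive vectors of a rod structure, this is a conical metric in the sense of \cite{LS}, with cone angles $2\pi\beta_k$. A smooth action has $\delta_k=1$ for all $k$.

By \cite[Lemmas 2.4 and 2.7]{LS}, which are proved on the $M_k$, we may write $g=h+G$. Here $h$ is a metric on $B$ and $G$ is a family of inner products on $\ft$. The metric $h$ extends smoothly by reflection across the rods, which meet at right angles. The function $\rho=\sqrt{\det G}$ vanishes to first order on the open rods. Near $p_k$ there are isothermal coordinates $x_1+ix_2=re^{i\theta}$, with $I_{k-1}=\{x_1=0\}$, in which
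\begin{equation}\label{eq:corner}
g=\dd x_1^2+\dd x_2^2+x_1^2\dd\varphi_1^2+x_2^2\dd\varphi_2^2+O(r^2),\qquad \rho=\delta_k^{-1}x_1x_2\,(1+O(r^2)).
\end{equation}
The angles $\varphi_1,\varphi_2$ are dual to $v_{k-1},v_k$, and the coefficients are smooth functions of $x_1^2,x_2^2$.

\subsection{The reduced equations}
Set $u=\log\rho$ and $\Phi=G/\rho$, a map to the hyperbolic plane. Given $\xi,\xi'\in\ft$ with $\det(\xi',\xi)=1$, upper half-plane coordinates for $\Phi$ are
\begin{equation}\label{eq:XY}
X=\rho/|\xi|^2,\qquad Y=G(\xi',\xi)/|\xi|^2,\qquad\text{where }|\xi|^2=G(\xi,\xi).
\end{equation}
The quantities
\[
T=\frac{\dd X^2+\dd Y^2}{2X^2},\qquad e=\tfrac12\tr_hT,\qquad J\,\dd A_h=-\frac{\dd X\wedge\dd Y}{2X^2}
\]
do not depend on $\xi,\xi'$. Let $K$ be the Gauss curvature of $h$. By \cite[Section 3]{LS}, the Einstein equation reads
\begin{equation}\label{eq:reduced}
\Delta\rho=-6l\rho,\qquad \Hess u=(K-3l)h-\tfrac12\dd u\otimes\dd u-T,\qquad \tr\nabla\dd\Phi=-\dd\Phi(\nabla u).
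\end{equation}
Taking a trace gives $e=K+\frac14|\dd u|^2$. The functions $w_\pm=l-K\mp J$ are smooth and even under the reflections, and $-w_\pm$ is an eigenvalue of $W^\pm$.

\begin{proposition}[Li--Sun]\label{prop:weyl}
Let $B$ be compact. For each sign, either $W^\pm\equiv0$ or $w_\pm>0$ on $B$. Moreover,
\begin{equation}\label{eq:weyl}
w_\pm\ge0,\qquad |W^\pm|^2\le6w_\pm^2,\qquad \Delta w_\pm\ge-3w_\pm^2.
\end{equation}
\end{proposition}

This combines Proposition 7.8 and Lemma 7.9 of \cite{LS} with the formula for $\Delta\log w$ displayed between them. Their proofs are maximum principle arguments on $B$ that use only \eqref{eq:reduced} and the boundary expansions. They therefore hold for all rod data.

\subsection{Differential identities}
Define
\[
\Lambda=l+\tfrac14|\dd u|^2,\qquad \hh=\Lambda h,\qquad V=\frac1{4\rho^2\Lambda}=\frac1{4l\rho^2+|\dd\rho|^2},
\]
and
\[
y=l/\Lambda,\qquad y_\pm=w_\pm/\Lambda,\qquad \nu=\sqrt{1-y}.
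\]
The function $V$ is smooth, positive and even across the open rods, and $V|\xi|^2=\det(\xi,v_k)^2$ on $I_k$. Near $p_k$, \eqref{eq:corner} gives
\begin{equation}\label{eq:Vcorner}
V=\frac{\delta_k^2}{r^2}(1+O(r^2)),\qquad V|\xi|^2=\det(\xi,v_{k-1})^2\sin^2\theta+\det(\xi,v_k)^2\cos^2\theta+O(r^2).
\end{equation}

Where $\dd u\ne0$, take the oriented $\hh$-orthonormal coframe whose first element is a positive multiple of $\dd u$. \emph{We use this coframe to write covectors as complex numbers.} Define $b_\pm$ and $b$ by
\begin{equation}\label{eq:b}
-\dd X/X=b_++b_-,\qquad \dd Y/X=i(b_+-b_-),\qquad b=b_+b_-.
\end{equation}
Let $\hD$ be the Laplacian of $\hh$.

\begin{lemma}\label{lem:identities}
We have $|b_\pm|^2=1-y_\pm$ and
\begin{gather}
\dd u=2\nu,\qquad \dd\log\Lambda=-\nu(3+b),\qquad \dd\log V=\nu(b-1),\label{eq:first}\\
\hD u=-4-2y,\qquad \hD\log V=2y+y_++y_--yy_+y_-.\label{eq:second}
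\end{gather}
The Gauss curvature of $\hh$ is $-4-\frac12yy_+y_-$.
\end{lemma}

\begin{proof}
Let $\eth=\mathbf e_1+i\mathbf e_2$, for an oriented $h$-orthonormal frame that is parallel at the point considered. Set
\[
a_0=\tfrac12\eth u,\qquad a_\pm=-\frac{\eth X\pm i\eth Y}{2X},\qquad \sigma=a_+a_-=\tfrac12T(\eth,\eth).
\]
Then $\Lambda=l+|a_0|^2$ and $|a_\pm|^2=e\pm J=\Lambda-w_\pm$. The equations \eqref{eq:reduced} give
\[
\eth a_0=-a_0^2-\sigma,\qquad \bar\eth a_0=-3l-2|a_0|^2,\qquad \bar\eth\sigma=-T(\nabla u,\eth)=-2\bar a_0\sigma-2ea_0.
\]
The first two imply $\eth\log\Lambda=-3a_0-\bar a_0\sigma/\Lambda$. We apply $\bar\eth$ and use $|\sigma|^2=2e\Lambda-\Lambda^2+w_+w_-$ and $e=K+|a_0|^2$. This gives
\[
\Delta\log\Lambda=9l+6|a_0|^2+\frac{2e|a_0|^2}{\Lambda}+\frac{l|\sigma|^2}{\Lambda^2}=8\Lambda+2K+\frac{lw_+w_-}{\Lambda^2}.
\]
All the claims follow, since $K=l-\frac12(w_++w_-)$, and $b_\pm=a_\pm/\sqrt\Lambda$ in the frame where $a_0>0$.
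\end{proof}

So $w_\pm\ge0$ says that $|b_\pm|\le1$. We will combine this with an elementary inequality.

\begin{lemma}\label{lem:mobius}
Let $\alpha>1$, $0<\beta<\alpha$, $\alpha+\beta\ge2$ and $|b_\pm|\le1$. Set $Z=\alpha+\beta b+b_++b_-$. Then
\[
\re\big(\bar Z(\alpha-\beta b)\big)\ge\big|\re\big(\bar Z(b_+-b_-)\big)\big|.
\]
Moreover $Z\ne0$ if $\alpha+\beta>2$, or if one of $|b_\pm|$ is less than $1$.
\end{lemma}

\begin{proof}
With $t=|b_+|$ we have
\[
|\alpha+b_+|^2-|1+\beta b_+|^2\ge\big(\alpha-1-(1-\beta)t\big)\big(\alpha+1-(1+\beta)t\big).
\]
Both factors are affine in $t$, positive at $t=0$ and nonnegative at $t=1$. They are positive at $t=1$ if $\alpha+\beta>2$. Put $A=\alpha+b_+$ and $A'=b_-(1+\beta b_+)$. Then $|A|\ge|A'|$, with strict inequality if $t<1$ or $\alpha+\beta>2$. Now $Z=A+A'$ and $\alpha-\beta b+b_+-b_-=A-A'$, and $\re\big(\overline{(A+A')}(A-A')\big)=|A|^2-|A'|^2$. Exchanging $b_+$ and $b_-$ gives the remaining cases.
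\end{proof}

\section{A priori estimates}\label{sec:estimates}

In this section $B$ is compact and $l=1$. Constants, including those implicit in $\asymp$, depend only on $m$ and on positive upper and lower bounds for the $\delta_k$.

At a critical point of $\rho$ we have $\Hess u<0$, by \eqref{eq:reduced} and $K\le1$. So every critical point is a nondegenerate maximum. Since $B^\circ$ is connected, there is only one, denoted $o$, and every ascending gradient line converges to it. Set $\rho_o=\rho(o)$. As $\dd\log(\rho\Lambda)=-\nu(1+b)$, the function $\rho\Lambda$ does not increase along these lines. Hence
\begin{equation}\label{eq:y}
y=1/\Lambda\le\rho/\rho_o.
\end{equation}

The metric $\hh$ is complete on $B^\circ$, because $u$ is proper and $|\dd u|_{\hh}\le2$. By Lemma \ref{lem:identities}, its curvature lies in $[-\frac92,-4]$. Let $\zeta:B\to\overline\D$ be a conformal map to the unit disk with $\zeta(o)=0$, and put $\zeta_k=\zeta(p_k)$. Let $h_P=(1-|\zeta|^2)^{-2}|\dd\zeta|^2$ be the hyperbolic metric of curvature $-4$. The Schwarz lemma of Ahlfors and Yau \cite{Yau}, applied in both directions, gives
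\begin{equation}\label{eq:schwarz}
\hh\le h_P\le\tfrac98\hh.
\end{equation}

\begin{lemma}\label{lem:rho}
The function $\rho/\rho_o$ is uniformly bounded in $C^{1,1/2}(\overline\D)$, and
\[
\tfrac12(1-|\zeta|)\le\rho/\rho_o\le C(1-|\zeta|).
\]
\end{lemma}

\begin{proof}
The $h_P$-distance from $0$ to $\zeta$ is $\frac12\log\frac{1+|\zeta|}{1-|\zeta|}$, and $|\dd u|_{h_P}\le2$. This gives the lower bound.

By \eqref{eq:y}, the gradient line from a point with $\rho/\rho_o=t$ to $o$ has $\hh$-length at most
\[
\int_t^1\frac{\dd s}{2s\sqrt{1-s}}\le\frac12\log\frac4t.
\]
Then \eqref{eq:schwarz} gives $t\le4(1-|\zeta|)^\gamma$, where $\gamma=\sqrt{8/9}>7/8$. Since $h=y\hh$, the Euclidean Laplacian $\Delta_0$ satisfies
\[
0\le-\Delta_0(\rho/\rho_o)\le6(\rho/\rho_o)^2(1-|\zeta|)^{-2}\le96(1-|\zeta|)^{2\gamma-2}.
\]
The right side is in $L^4(\D)$, and $\rho=0$ on $\partial\D$. So $\rho/\rho_o$ is bounded in $W^{2,4}\subset C^{1,1/2}$, which also gives the upper bound.
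\end{proof}

Let $\kappa_k\in[\rho_o/2,C\rho_o]$ be the length of the Euclidean gradient of $\rho$ at $\zeta_k$. Set
\[
c_k=\frac{\delta_k}{\sqrt{8\kappa_k}},\qquad P_k=\frac{1-|\zeta|^2}{|\zeta-\zeta_k|^2}.
\]

\begin{proposition}\label{prop:twosided}
We have
\begin{equation}\label{eq:twosided}
\max_kc_kP_k^{1/2}\le\sqrt\rho\,V\le\sum_kc_kP_k^{1/2}.
\end{equation}
Consequently $(2\sum_k\delta_k)^{-1}\le\rho_o\le C$, and
\begin{equation}\label{eq:metric}
h\asymp\sum_k\frac{|\dd\zeta|^2}{|\zeta-\zeta_k|}.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=\sqrt\rho\,V$. In the coordinates \eqref{eq:corner} there is $\mu>0$ with $|\zeta-\zeta_k|\sim\mu r^2$ and $1-|\zeta|\sim2\mu x_1x_2$. So $\kappa_k=1/(2\mu\delta_k)$, and \eqref{eq:Vcorner} gives
\begin{equation}\label{eq:pole}
V\sim\frac{\delta_k}{2\kappa_k|\zeta-\zeta_k|},\qquad U\sim c_kP_k^{1/2}\qquad\text{as }\zeta\to\zeta_k.
\end{equation}
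Near the open rods, $U=O(\sqrt{1-|\zeta|})$. Lemma \ref{lem:identities} gives $\dd\log U=\nu b$ and
\[
\hD U/U=-1+y_+y_-+yy_+(1-y_-)+yy_-(1-y_+)\ge-1.
\]
By \eqref{eq:schwarz}, it follows that $|\dd\log U|_{h_P}\le1$ and $\Delta_{h_P}U\ge-U$.

Along an $h_P$-geodesic leaving $\zeta_k$, the function $\log P_k^{1/2}$ decreases at unit rate. So $U/P_k^{1/2}$ is nondecreasing along it, which proves the lower bound in \eqref{eq:twosided}.

The functions
\[
\phi=\sum_kc_kP_k^{1/2},\qquad \psi=\int_0^{2\pi}\frac{\sqrt{1-|\zeta|^2}}{|\zeta-e^{it}|}\,\dd t
\]
are positive solutions of $\Delta_{h_P}f=-f$, and $\psi/\sqrt{1-|\zeta|}\to\infty$ at $\partial\D$. For $\varepsilon>0$, the ratio $U/(\phi+\varepsilon\psi)$ therefore has upper limit at most $1$ at every boundary point. A subsolution divided by a positive solution obeys the maximum principle. So $U\le\phi+\varepsilon\psi$, and we let $\varepsilon\to0$.

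Evaluating \eqref{eq:twosided} at $o$, where $U=\frac14\rho_o^{-3/2}$, gives the bounds on $\rho_o$. Finally $h=4\rho^2V\hh\asymp V|\dd\zeta|^2$, so \eqref{eq:metric} follows from \eqref{eq:twosided} and Lemma \ref{lem:rho}.
\end{proof}

\begin{remark}
For a smooth action this gives $\operatorname{Vol}(M,g)=\frac{2\pi^2}3\int_{\partial\D}|\nabla\rho|\ge\pi^3/(3\chi(M))$. This is a quantitative form of the noncollapsing theorem \cite[Theorem 3.13]{LS}.
\end{remark}

\section{End structure of the moduli space}\label{sec:ends}

Rod data and regular metrics make equal sense when $B$ is the closed half-plane. It then has vertices $z_1<\dots<z_n$ and rods $I_0,\dots,I_n$.

\begin{definition}\label{def:ALE}
An \emph{ALE instanton with rod data $(v_0,\dots,v_n)$} is a regular Ricci-flat metric over the half-plane $\{\omega=z+i\rho:\rho\ge0\}$ with the following properties.
\begin{itemize}
\item $\det G=\rho^2$ and $h=V(\dd\rho^2+\dd z^2)$.
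\item $D=|\det(v_0,v_n)|\ne0$.
\item As $s\to\infty$, the pullback of $g/s$ by $\omega\mapsto s\omega$ converges smoothly, away from $\omega=0$, to the flat metric in \eqref{eq:corner} with rod data $(v_0,v_n)$.
\end{itemize}
\end{definition}

In particular $V\sim D/(2|\omega|)$ at infinity. As in \eqref{eq:pole}, $V\sim\delta_k/(2|\omega-z_k|)$ at $z_k$. We will not need a rate of convergence at infinity, for which see \cite{BKN}.

\begin{theorem}\label{thm:compact}
Let $g_j$ be toric Einstein metrics with $l=1$, whose rod data converge to rod data $\bv$. Then at least one of the following holds.
\begin{enumerate}
\item After pulling back by diffeomorphisms of $B$ that preserve the orientation and each rod, a subsequence converges smoothly to a toric Einstein metric with rod data $\bv$.
\item Some chain of $\bv$ is the rod data of an ALE instanton.
\end{enumerate}
\end{theorem}

\subsection{Local convergence}
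A \emph{reflected chart} is a conformal coordinate $\varsigma$ on the disk obtained by reflecting a neighborhood of a point of $B$ across the rods through that point. If $\omega$ maps $B$ locally to a half-plane, we can take $\varsigma=(\omega-\omega(p))^{1/2}$ at a vertex $p$, and $\varsigma=\omega$ elsewhere. So wherever the points $\zeta_k$ stay apart, \eqref{eq:metric} says that $h\asymp|\dd\varsigma|^2$.

\begin{lemma}\label{lem:local}
Let $g_j$ be regular Einstein metrics with bounded $l_j$ that satisfy \eqref{eq:weyl}. Suppose they are defined over a connected domain $\Omega$, covered by reflected charts in which $h_j=e^{2f_j}|\dd\varsigma|^2$ with $f_j$ uniformly bounded.

Then along a subsequence, the metrics $h_j$, the curvature tensors and the Killing fields of the rods meeting $\Omega$ converge smoothly on compact subsets. If $\Omega$ contains a vertex and the rod data converge, then $g_j$ converges smoothly to a regular Einstein metric.
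\end{lemma}

\begin{proof}
We drop $j$ and work on the unit disk of a reflected chart, where
\[
\Delta_0f=\big(\tfrac12(w_++w_-)-l\big)e^{2f}.
\]
Since $f$ is bounded, Jensen's formula on disks of radius $\frac12$ shows that the integral of $w_++w_-$ over a disk of small radius $r$ is at most $C/|\log r|$. Also $\Delta_0w_\pm\ge-Cw_\pm^2$ by \eqref{eq:weyl}.

We now use the mean value inequality \cite[Section 4.3]{MS}. It states that if $w\ge0$ and $\Delta_0w\ge-Cw^2$ on a disk of radius $r$, and $\int w<\pi/(8C)$, then $w\le8(\pi r^2)^{-1}\int w$ at the center. So $w_\pm$ are locally bounded, and by \eqref{eq:weyl} so is the full curvature tensor. Shi's local estimates \cite{Shi}, applied on the smooth Einstein manifolds $M_k$, bound all its covariant derivatives. They require no lower bound on the injectivity radius.

The reflected disk is a totally geodesic surface in $M_k$. Hence all derivatives of $K$ are bounded, and elliptic regularity bounds $f$ in every $C^s$. Along a curve, a Killing field $\xi$ and its derivative $\nabla\xi$ satisfy a linear ODE whose coefficients are given by the curvature. For $\xi=v_k$, at a point of $I_k$ we have $\xi=0$ and $\nabla\xi$ is a unit rotation. So $v_k$ and all its derivatives are bounded on compact subsets of $\Omega$. The Arzel\`a--Ascoli theorem gives the first claim.

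If $\Omega$ contains a vertex, the two adjacent rod vectors converge to a basis of $\ft$, so $G$ converges smoothly in all reflected charts. The limit of $\rho$ is a nonnegative solution of $\Delta\rho=-6l\rho$, and it is nonzero near the vertex. It is therefore positive in the interior and has nonzero normal derivative on the open rods. The parity and normalization conditions that express regularity \cite[Lemma 2.7]{LS} pass to the limit. A smooth even function is a smooth function of the squared variable, continuously in the $C^\infty$ topology. So the convergence is smooth on each $M_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}
Let $s_j$ be the least distance between two of the points $\zeta_k$ for $g_j$. If $s_j\not\to0$, then \eqref{eq:metric} and Lemma \ref{lem:local} give the first alternative. Suppose that $s_j\to0$.

\medskip\noindent\textbf{Step 1. The Ricci-flat limit.}
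Rotate the disk so that one point of a closest pair is $\zeta=1$. Use the half-plane coordinate
\[
\omega=\frac{2i}{s_j}\,\frac{1-\zeta}{1+\zeta}
\]
and the metrics $g_j/s_j$, which have $l=s_j$. Along a subsequence, $n\ge2$ consecutive vertices converge to distinct points $z_1<\dots<z_n$, and the others tend to infinity. By \eqref{eq:metric} and Lemma \ref{lem:local}, we obtain a regular Ricci-flat limit $g$. Its rod data $(v_0,\dots,v_n)$ are a chain of $\bv$, it satisfies \eqref{eq:weyl}, and
\[
h\asymp\sum_{k=1}^n\frac{|\dd\omega|^2}{|\omega-z_k|}.
\]
By the $C^{1,1/2}$ bound in Lemma \ref{lem:rho}, the limit of $\rho$ is a positive multiple of $\im\omega$. After dilating $\omega$ we have $\rho=\im\omega$, and then $h=V|\dd\omega|^2$.

For the compact metrics, Gauss--Bonnet gives
\[
\tfrac12\int_B(w_++w_-)\,\dd A=\operatorname{Area}(B)+\tfrac\pi2(m-4),
\]
which is bounded by \eqref{eq:metric}. The integral on the left is scale invariant, so it is finite for $g$.

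\medskip\noindent\textbf{Step 2. The asymptotics.}
Apply Lemma \ref{lem:local} to the rescalings $g/s$, with $s\to\infty$, on the half-plane minus the origin. Since $w_\pm$ are integrable, any limit has $w_\pm=0$, so its curvature vanishes. The limit of $\log(|\omega|V)$ is then a bounded harmonic function on $\C\setminus\{0\}$ after reflection, hence constant. So the limit of $h$ is a flat quadrant $\dd x_1^2+\dd x_2^2$, with $I_0=\{x_1=0\}$.

The Killing fields $v_0,v_n$ converge to sections of the flat vertical bundle with vanishing second derivative. By their normalization on the rods, the limits are $x_1\mathbf e_3$ and $x_2\mathbf e_4$ for parallel unit sections $\mathbf e_3,\mathbf e_4$. Their inner product must be even in $x_1$, so $\mathbf e_3\perp\mathbf e_4$. Thus $v_0$ and $v_n$ are linearly independent, and the limit is the flat metric with rod data $(v_0,v_n)$. It does not depend on the subsequence, so $g$ is an ALE instanton. \qed

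\section{Toric ALE gravitational instantons}\label{sec:ALE}

For an ALE instanton we have $y=0$, $\nu=1$ and $\hh=(\dd\rho^2+\dd z^2)/(4\rho^2)$. The curvature tends to zero at infinity. So the maximum principle argument in the proof of \cite[Lemma A.20]{LS} shows that, for each sign, either $W^\pm\equiv0$ or $w_\pm>0$ on the closed half-plane.

\begin{proposition}\label{prop:ALE}
Let $(v_0,\dots,v_n)$, with $n\ge2$, be the rod data of an ALE instanton.
\begin{enumerate}
\item We have $\sum_k\delta_k^2<D^2\le(\sum_k\delta_k)^2$.
\item If $W^+\not\equiv0$ and $W^-\not\equiv0$, then $v_1,\dots,v_{n-1}$ lie in the interior of the parallelogram with vertices $\pm v_0,\pm v_n$.
\item Otherwise, for suitable signs, $v_0,\dots,v_n$ are distinct points of an affine line, in this order.
\end{enumerate}
In particular, $\|v_k\|<\max\{\|v_0\|,\|v_n\|\}$ for $0<k<n$ and every Euclidean norm on $\ft$.
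\end{proposition}

\begin{proof}
(1) Let $L_p=\partial_\rho^2+\partial_z^2+p\rho^{-1}\partial_\rho$, the axisymmetric Laplacian on $\R^{p+2}$. By Lemma \ref{lem:identities},
\[
4\rho^2L_pV^p=pV^p\big(y_++y_--p(1-|b|^2)\big).
\]
Hence
\[
4\rho^2L_1V=y_+y_-V\ge0,\qquad 4\rho^2L_2V^2=-2\big(y_+(1-y_-)+y_-(1-y_+)\big)V^2\le0.
\]
Let $R_k=|\omega-z_k|$. The maximum principle in $\R^3$ and in $\R^4$ gives
\[
\sum_k\frac{\delta_k^2}{4R_k^2}\le V^2,\qquad V\le\sum_k\frac{\delta_k}{2R_k}.
\]
Letting $\omega\to\infty$ gives both inequalities in their non-strict form. If one of $W^\pm$ vanishes, then $V$ is harmonic on $\R^3$, so $D=\sum_k\delta_k>(\sum_k\delta_k^2)^{1/2}$. If neither vanishes, then $L_2V^2<0$ near the axis. The nonnegative superharmonic function $V^2-\sum_k\delta_k^2/(4R_k^2)$ is then at least $c|\omega|^{-2}$ near infinity, for some $c>0$. So the first inequality is strict in both cases.

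(2) Fix $\xi\ne0$ and set $H=V|\xi|^2$. By \eqref{eq:b} and \eqref{eq:first},
\[
\dd\log H=1+b+b_++b_-=A_+A_-,\qquad A_\pm=1+b_\pm.
\]
For $\varepsilon>0$, the function $\rho^\varepsilon H$ vanishes on the axis. It has no critical point, by Lemma \ref{lem:mobius} with $\alpha=1+2\varepsilon$ and $\beta=1$. So its maximum on a large half-disk is attained on the semicircle. Let $\varepsilon\to0$, and then let the radius tend to infinity. The formula \eqref{eq:Vcorner} for the flat cone gives
\begin{equation}\label{eq:Hmax}
H\le\max\{\det(\xi,v_0)^2,\det(\xi,v_n)^2\}.
\end{equation}
Since $H=\det(\xi,v_k)^2$ on $I_k$, it remains to show that \eqref{eq:Hmax} is strict on every finite rod. We may assume $\det(\xi,v_k)\ne0$.

Let $z_*$ be a maximum point of $|\xi|^2$ on $I_k$. It is an interior point of the rod, because $\xi$ vanishes at the vertices. We have
\[
\im(b_++b_-)=2\rho\,\partial_z\log|\xi|^2,\qquad \im(b_+-b_-)=-2|\xi|^2\partial_\rho Y,
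\]
and $|\xi|^2$ and $Y$ are smooth and even in $\rho$. So on the line $z=z_*$ we have $\im A_\pm=\pm c\rho+O(\rho^3)$ for some $c\in\R$. Also $2\re A_\pm=|A_\pm|^2+y_\pm\ge4\rho^2Vw_\pm$. On this line, therefore,
\[
2\rho\,\partial_\rho\log H=\re(A_+A_-)\ge4\rho^4V^2w_+w_-+c^2\rho^2+O(|c|\rho^4+\rho^6).
\]
This is positive for small $\rho>0$, whether or not $c=0$. Thus $H$ takes values larger than its value on $I_k$, and the inequality is strict there.

(3) Suppose $W^+=0$. For every $\xi\in\ft$ the two-form $(\nabla\xi)^+$ is parallel, so its norm is constant. At a vertex, this norm is the absolute value of a linear form in $\xi$, normalized to equal $1$ on the two adjacent rod vectors. So there is a single linear form $\gamma$ with $|\gamma(v_k)|=1$ for all $k$. After choosing signs and a unimodular basis, $v_k=(1,t_k)$. The equality $D=\sum_k\delta_k$ from (1) becomes $|t_n-t_0|=\sum_k|t_k-t_{k-1}|$. Hence the $t_k$ are strictly monotone.
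\end{proof}

\section{Proof of Theorem \ref{thm:existence}}\label{sec:existence}

\subsection{The virtual count}
Let $\mathcal M(\bv)$ be the space of toric Einstein metrics with $l=1$ and rod data $\bv$. We identify metrics that differ by a regular orientation-preserving diffeomorphism commuting with $\ft$ and preserving each rod. Write $\mathcal E(g)=\Ric(g)-\frac12\Scal_gg+3g$.

When $\mathcal M(\bv)$ is compact, its virtual count $\fn(\bv)\in\Z/2\Z$ is defined as in \cite[Section 9.1]{LS}. One chooses equivariant maps $g\mapsto\tau_1(g),\dots,\tau_q(g)$, with values in divergence-free invariant symmetric two-tensors, that span the cokernel of the gauged linearized Einstein operator along $\mathcal M(\bv)$. Then $\fn(\bv)$ is the number, modulo $2$, of solutions near $\mathcal M(\bv)$ of
\begin{equation}\label{eq:stab}
\mathcal E(g)=\sum_{a=1}^q\lambda_a\tau_a(g)
\end{equation}
for a small generic $\lambda\in\R^q$. It is independent of the choices, and it is zero if $\mathcal M(\bv)$ is empty. We use the following result.

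\begin{theorem}[{\cite[Theorem 9.2]{LS}}]\label{thm:LS}
If every $v_i$ is one of $(1,0),(0,1),(1,1)$, then $\fn(\bv)=1$.
\end{theorem}

The local theory behind the definition is developed for conical metrics in \cite[Sections 4.3--4.5]{LS}, with the cone angle as a parameter. Regularity is proved there in local developments, that is, on the $M_k$, and all integrals are integrals over $B$ against $\rho\,\dd A$. So the theory applies to any fixed rod data. To vary the directions, we need to supply an identification of the function spaces.

\begin{proposition}\label{prop:cobordism}
Let $\bv^t$, $0\le t\le1$, be a piecewise smooth path of rod data. Suppose that no chain of any $\bv^t$ is the rod data of an ALE instanton. Then $\fn(\bv^0)=\fn(\bv^1)$.
\end{proposition}

\begin{proof}
We may assume the path is smooth. Fix $t_0$. Let $\mathsf L_k^t$ be the linear map of $\ft$ taking $(v_{k-1}^{t_0},v_k^{t_0})$ to $(v_{k-1}^t,v_k^t)$, with signs chosen continuously. It identifies the manifolds $M_k$ for $t_0$ and $t$. Take a partition of unity $\chi_k$ subordinate to the $B_k$ and smooth in reflected charts. On invariant tensors, set
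\[
\mathcal J_t=\sum_k\chi_k(\mathsf L_k^t)_*.
\]
The map $(\mathsf L_k^t)^{-1}\mathsf L_{k+1}^t$ fixes $v_k^{t_0}$. In the local model $\C\times\R\times\R$ over $I_k$ it has the form
\[
(x,s,\varphi)\longmapsto(e^{ic\varphi}x,s,c'\varphi),
\]
with constants $c,c'$ depending smoothly on $t$. On invariant tensors it acts through the substitution $\dd x\mapsto\dd x+icx\,\dd\varphi$, $\dd\varphi\mapsto c'\dd\varphi$, which is a smooth bundle map. So in every local model $\mathcal J_t$ is a smooth bundle map, smooth in $t$ and equal to the identity at $t_0$. For $t$ near $t_0$, it identifies the Sobolev spaces of regular tensors for $\bv^{t_0}$ and $\bv^t$. In the resulting topology, $\bigcup_t\{t\}\times\mathcal M(\bv^t)$ is compact by Theorem \ref{thm:compact}.

Near $g_0\in\mathcal M(\bv^{t_0})$, write $g=\mathcal J_t(g_0+\mathsf k)$. With $\delta_g=-\diver_g$, consider the smooth map
\[
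\Psi(t,\mathsf k)=\mathcal J_t^{-1}\big(\mathcal E(g)-\delta_g^*\delta_g\mathcal J_tg_0\big)
\]
from $\R\times L^2_8$ to $L^2_6$. This is the map of \cite[Section 4.4]{LS}, with $\mathcal J_t$ in place of the identification that changes the cone angle. Its derivative in $\mathsf k$ at $(t_0,0)$ is the gauged linearized Einstein operator, which is self-adjoint and Fredholm of index zero \cite[Lemma 4.3]{LS}. Its zeros form a local slice for the moduli space \cite[Proposition 4.4]{LS}.

By compactness, the construction in the proof of \cite[Proposition 4.6]{LS} gives finitely many sections $\tau_a$ that span the cokernels for all $t$ at once. As in that proof, the solutions $(t,[g],\lambda)$ of \eqref{eq:stab} near $\lambda=0$ form a $C^2$ manifold of dimension $q+1$. The function $t$ is a submersion on it, because the stabilized linearization is surjective at fixed $t$.

Take a relatively compact neighborhood of $\{\lambda=0\}$ in this manifold. Choose a small $\lambda$ that is a regular value on it and on its two faces $t=0,1$. The corresponding fiber is a compact one-manifold. Its boundary consists of the solutions counted by $\fn(\bv^0)$ and $\fn(\bv^1)$, so the two counts agree.
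\end{proof}

\subsection{Deforming the rod data}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $\bv$ be the rod structure of a stable action. Give $\ft$ the Euclidean norm $\|(p,q)\|^2=p^2-pq+q^2$. The vectors $(1,0),(1,1),(0,1)$ have norm $1$ and make consecutive angles $\pi/3$. Every nonzero lattice vector has norm at least $1$.

\medskip\noindent\textbf{Step 1. Stability implies $|e_i|\le1$.}
Suppose $|e_1|\ge2$, and choose signs so that $v_0+v_2=|e_1|v_1$. With $\beta=|e_1|/2\ge1$, the vector $v_1$ is the midpoint of $v_0/\beta$ and $v_2/\beta$. These are the rod data of the Eguchi--Hanson metric, so the chain $(v_0,v_1,v_2)$ is destabilizing.

\medskip\noindent\textbf{Step 2. Truncation.}
For $1\le t\le\max_i\|v_i\|$, set
\[
v_i^t=\min\{1,t/\|v_i\|\}\,v_i.
\]
This path joins the list of unit vectors $v_i/\|v_i\|$ to $\bv$. Suppose a chain $(v_0^t,\dots,v_n^t)$ were the rod data of an ALE instanton. By Proposition \ref{prop:ALE}, $\|v_k^t\|<t$ for $0<k<n$. Hence $v_k^t=v_k$ for these $k$, while $v_0^t=v_0/\beta_0$ and $v_n^t=v_n/\beta_n$ with $\beta_0,\beta_n\ge1$. The chain would then be destabilizing, contrary to our assumption.

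\medskip\noindent\textbf{Step 3. Rotation.}
Lift the directions of the $v_i$ to angles $\theta_i$ with $0<\theta_i-\theta_{i+1}<\pi$. Then $\theta_1-\theta_{m+1}=\ell\pi$ for an integer $\ell$. By \cite[Sections 2.1 and 7]{LS},
\[
2\ell-m=\tau(M)=\tfrac13\sum_ie_i.
\]
Step 1 therefore gives $m\le3\ell\le2m$. Choose angles $\theta_i'\in\frac\pi3\Z$, measured from $(1,0)$, such that $2m-3\ell$ of the differences $\theta'_i-\theta'_{i+1}$ equal $\pi/3$ and the other $3\ell-m$ equal $2\pi/3$. The differences sum to $\ell\pi$. The unit vectors with these angles form a rod structure $\bv'$ as in Theorem \ref{thm:LS}.

The unit vectors with angles $(1-s)\theta_i+s\theta_i'$, for $0\le s\le1$, form a path of rod data. By Proposition \ref{prop:ALE}, no chain of unit vectors is the rod data of an ALE instanton.

\medskip
Proposition \ref{prop:cobordism} applies to both paths and gives $\fn(\bv)=\fn(\bv')=1$. In particular $\mathcal M(\bv)$ is nonempty.
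\end{proof}

\section{Proof of Theorem \ref{thm:obstruction}}\label{sec:obstruction}

Let $g$ be an invariant Einstein metric. Its Einstein constant is positive by Bochner's theorem, so we may take $l=1$.

\subsection{A divergence inequality}
On $B^\circ\setminus\{o\}$ we have $0<\nu<1$. Set
\[
F=\rho V,\qquad \Theta=\frac{2F}{1+\nu},\qquad \vartheta=\frac{\dd F-\Theta\,\dd u}{\nu},\qquad \alpha=\frac{3-\nu}2,\qquad \beta=\frac{1+\nu}2.
\]
Then $\alpha>1>\beta>0$ and $\alpha+\beta=2$. From \eqref{eq:first} we get $\dd\log F=\nu(1+b)$ and $\dd\nu=-\frac y2(3+b)$. Hence
\begin{equation}\label{eq:theta}
\dd\log\Theta=\alpha+\beta b,\qquad \vartheta=-\Theta(\alpha-\beta b).
\end{equation}

\begin{lemma}\label{lem:div}
We have $\diver_{\hh}\vartheta>0$ on $B^\circ\setminus\{o\}$. The outward flux of $\vartheta$ vanishes on the open rods. On a shrinking arc around $p_k$, its density converges to $2\delta_k\sin\theta\cos\theta\,\dd\theta$, which has total mass $\delta_k$.
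\end{lemma}

\begin{proof}
By \eqref{eq:second}, $\hD\log F=-4+y_++y_--yy_+y_-$. Using $|b|^2=(1-y_+)(1-y_-)$, we compute
\begin{align*}
\frac\nu F\diver_{\hh}\frac{\dd F}\nu&=\hD\log F+\nu^2|1+b|^2+\frac y2\big(3+4\re b+|b|^2\big)\\
&=-2+2\re b+\frac y2(y_++y_--y_+y_-)+\nu^2y_+y_-,\\
\frac\nu F\diver_{\hh}\frac{\Theta\,\dd u}\nu&=\frac2{1+\nu}\Big(-4-2y+2\nu(\alpha+\beta\re b)+y(3+\re b)\Big)\\
&=-2+2\re b-\frac{4(1-\nu)^2}{1+\nu}.
\end{align*}
The difference is positive because $0\le y_\pm\le1$.

For the boundary behavior, write
\[
\nu\vartheta=\rho\,\dd V-\frac{1-\nu}{1+\nu}\,V\dd\rho,\qquad 0\le1-\nu\le y=4\rho^2V.
\]
Both terms of $\nu\vartheta$ tend to zero on the open rods. Near $p_k$ the second is $O(r)$. By \eqref{eq:corner} and \eqref{eq:Vcorner}, $-r\rho\,\partial_rV\to2\delta_k\sin\theta\cos\theta$.
\end{proof}

\subsection{Enclosed chains}

\begin{proposition}\label{prop:enclosed}
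Every enclosed chain satisfies $D<n$.
\end{proposition}

\begin{proof}
Here $m\ge3$, so $g$ is not the round sphere, and one of $w_\pm$ is positive everywhere. Let $\eta=\pm(v_0-v_n)/D$, with the sign chosen so that $\det(v_0,\eta)=1$. Since the chain is enclosed,
\[
|\det(\eta,v_0)|=|\det(\eta,v_n)|=1,\qquad |\det(\eta,v_k)|<1\quad(0<k<n).
\]
Define $X,Y$ by \eqref{eq:XY} with $(\xi',\xi)=(v_0,\eta)$. Then $Y=0$ on $I_0$ and $|Y|=D$ on $I_n$. Set
\[
H=\frac\Theta X=\frac{2V|\eta|^2}{1+\nu}.
\]
By \eqref{eq:b} and \eqref{eq:theta},
\[
\dd\log H=Z:=\alpha+\beta b+b_++b_-,
\]
and $Z\ne0$ on $B^\circ\setminus\{o\}$ by Lemma \ref{lem:mobius}.

Let $\widetilde B$ be obtained from $B$ by replacing each vertex with the arc of directions $\theta\in[0,\pi/2]$. The function $H$ is smooth on $\widetilde B\setminus\{o\}$, and $Y$ is smooth where $H\ne0$. We have $H=\det(\eta,v_k)^2$ on $I_k$, and $H$ is given on the new arcs by \eqref{eq:Vcorner}. Fix $c$ with
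\[
\max_{0<k<n}\det(\eta,v_k)^2<c<1.
\]
On the part of $\partial\widetilde B$ running from $I_0$ through the chain to $I_n$, there are exactly two points where $H=c$. They are a point $q_1$ over $p_1$ and a point $q_n$ over $p_n$. At both, $\partial_\theta H\ne0$.

\medskip\noindent\textbf{Step 1. A level curve around the chain.}
For $\varepsilon>0$, the function $\rho^\varepsilon H$ vanishes on $\partial B$. By Lemma \ref{lem:mobius}, with $\alpha$ replaced by $\alpha+2\varepsilon\nu$, it has no critical point in $B^\circ\setminus\{o\}$. So each of its nonempty superlevel sets is connected and contains $o$.

Choose two interior points, joined to $I_0$ and to $I_n$ respectively by segments on which $H>c$. For small $\varepsilon$, both lie in the connected set
\[
\{\rho^\varepsilon H>c\rho_o^\varepsilon\}\subset\{H>c\}.
\]
Hence one component $\mathcal C$ of $\{H>c\}$ contains $o$ and meets both $I_0$ and $I_n$.

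The level set $\{H=c\}$ is smooth. Its arc $\gamma$ starting at $q_1$ ends on $\partial\widetilde B$, and it cannot cross a path in $\mathcal C$ from $I_0$ to $I_n$. So it ends at $q_n$. It cuts off a disk $\Omega$ that contains $I_1,\dots,I_{n-1}$ and is disjoint from $\mathcal C$. In particular $o\notin\Omega$. The outward $\hh$-unit normal of $\Omega$ along $\gamma$ is $\mathbf n=Z/|Z|$.

\medskip\noindent\textbf{Step 2. The flux across the level curve.}
On $\gamma$ we have $\Theta=cX$. By \eqref{eq:theta}, Lemma \ref{lem:mobius} and \eqref{eq:b},
\[
-\vartheta(\mathbf n)=\frac\Theta{|Z|}\re\big(\bar Z(\alpha-\beta b)\big)\ge\frac{cX}{|Z|}\big|\re\big(\bar Z(b_+-b_-)\big)\big|=c\,|\dd Y(i\mathbf n)|.
\]
The vector $i\mathbf n$ is the unit tangent of $\gamma$. The divergence theorem and Lemma \ref{lem:div} now give
\[
n=\sum_{k=1}^n\delta_k\ge\int_\Omega\diver_{\hh}\vartheta\,\dd A_{\hh}+c\,|Y(q_n)-Y(q_1)|.
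\]
Let $c\to1$. Then $q_1$ tends to $I_0$ and $q_n$ tends to $I_n$, so the last term tends to $D$. The region $\Omega$ contains a fixed neighborhood of an interior point of $I_1$, so the integral stays above a positive constant. Therefore $D<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
We use induction on $n$. The case $n=2$ is \cite[Proposition 7.11]{LS}. Let $n\ge3$. By Proposition \ref{prop:enclosed}, we may assume that $D\ne0$ and that some $v_k$ with $0<k<n$ is not in the open parallelogram. By Cramer's rule, this means that
\[
D\le|\det(v_0,v_k)|+|\det(v_k,v_n)|.
\]
By induction the two terms are at most $k$ and $n-k$. At least one of $k$ and $n-k$ exceeds $1$, and the corresponding inequality is strict.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion} and Corollary \ref{cor:class}}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
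Suppose that $(v_0/\beta_0,v_1,\dots,v_{n-1},v_n/\beta_n)$ is the rod data of an ALE instanton, with $\beta_0,\beta_n\ge1$.

In case (3) of Proposition \ref{prop:ALE}, the first three vectors lie in order on a line. So the absolute value of the determinant of the first and third is the sum of those of the two adjacent pairs. This gives $|e_1|=\beta_0+1$ if $n\ge3$, and $|e_1|=\beta_0+\beta_2$ if $n=2$. Both contradict $|e_1|\le1$.

In case (2), the chain $(v_0,\dots,v_n)$ is enclosed, since its parallelogram contains that of $v_0/\beta_0$ and $v_n/\beta_n$. Part (1) then gives
\[
\frac{D^2}{\beta_0^2\beta_n^2}>\frac1{\beta_0^2}+\frac1{\beta_n^2}+n-2.
\]
Hence $D^2>n$, contrary to the hypothesis.
\end{proof}

\begin{lemma}\label{lem:five}
If $|e_i|\le1$ for all $i$, then every enclosed chain has $n\ge3$ and $D\ge5$.
\end{lemma}

\begin{proof}
For an enclosed chain, $|\det(v_0,v_k)|+|\det(v_k,v_n)|<D$ whenever $0<k<n$. Set $a=|\det(v_1,v_n)|$. The case $k=1$ gives $a\le D-2$. This rules out $n=2$, where $D=|e_1|\le1$.

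Since $v_2\ne\pm v_0$, we have $|e_1|=1$ and $v_2=\pm v_0\pm v_1$. So $|\det(v_2,v_n)|\ge D-a$, and the case $k=2$ gives $a\ge2$. Finally $\gcd(a,D)=1$, because $(v_0,v_1)$ is a lattice basis and $v_n$ is primitive. No such $a$ exists when $D\le4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
The condition $|e_i|\le1$ is necessary in all three parts. For part (3), this is because the connected sums do not change the $e_i$. We assume it from now on.

(1) Choose signs along a chain so that $v_{k+1}=e_kv_k-v_{k-1}$ and $\det(v_0,v_1)=1$. Then $d_k=\det(v_0,v_k)$ satisfies
\[
d_2=e_1,\qquad d_3=e_1e_2-1,\qquad d_4=e_3d_3-e_1,\qquad d_5=e_4d_4-d_3.
\]
So $|d_k|\le4$ for $k\le5$, except that $|d_5|=5$ when $(e_1,\dots,e_4)=\pm(1,-1,1,-1)$. If this pattern occurs, Theorem \ref{thm:obstruction} excludes an Einstein metric. Suppose it does not occur. Since $m\le11$, any two rods are at most five steps apart, so all determinants are at most $4$. By Lemma \ref{lem:five} there is no enclosed chain, and Theorem \ref{thm:criterion} applies.

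(2) As we go around the boundary, each new direction is the sum or difference of the two preceding vectors. The largest determinant among the directions seen so far is $1$ for three directions, and it at most doubles with each further one. With five directions it is at most $4$, so there is no enclosed chain.

The circle generated by a primitive vector $\eta$ acts semi-freely exactly when $|\det(\eta,v_i)|\le1$ for all $i$. In an enclosed chain this would force $\det(\eta,v_k)=0$ for $0<k<n$. That is impossible, since $n\ge3$ and $v_1,v_2$ are independent. In both cases Theorem \ref{thm:criterion} applies.

(3) An equivariant connected sum with $q$ copies of $\mathbb S^2\times\mathbb S^2$ replaces a corner $(v,v')$ by $(v,(v',v)^q,v')$, and the new spheres have self-intersection zero. Do this at every corner, with
\[
2q+1\ge\max_{i,k}\det(v_i,v_k)^2.
\]
A chain of length at most $2q+1$ then involves only three consecutive original directions, so it has $D\le1$. A longer chain has $D^2\le n$. Theorem \ref{thm:criterion} applies.
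\end{proof}

\section{Discussion}\label{sec:discussion}

Theorems \ref{thm:criterion} and \ref{thm:obstruction} decide every action except those that contain an enclosed chain with $\sqrt n<D<n$. Theorem \ref{thm:existence} also covers these when they are stable, but we have not proved its converse.

\begin{question}
Is every action that preserves an Einstein metric stable?
\end{question}

The first cases that our arithmetic criteria leave open have $\chi=12$. In the notation of Remark \ref{rem:examples}, one of them contains the enclosed chain $(f_0,f_2,f_1,f_2,f_3,f_4,f_5)$, for which $n=6$ and $D=5$. A conical version of the closed formula in \cite{ADN1} would turn stability into a finite system of polynomial conditions.

The converse appears closely related to the question of Li and Sun whether a toric Einstein metric is unique and nondegenerate for its rod structure \cite[Section 10]{LS}. Our count is only modulo $2$, and it leaves that question open.

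\end{document}
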